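# Nash equilibria of random bimatrix games in near-linear expected time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bárány, Vempala and Vetta showed in 2005 that a bimatrix game with independent Gaussian or uniform payoffs can be solved in polynomial time with high probability. They asked whether it can be solved in expected polynomial time. We show that it can, for both distributions: an exact equilibrium of an $n\times n$ game can be found in expected time $n^2(\log n)^{O(1)}$. Even plain support enumeration has polynomial expected running time. The main step is a large-deviation bound: for every $\varepsilon>0$, the probability that no equilibrium has support size at most $\varepsilon\log n$ is $e^{-\omega(n)}$.

## 1. Introduction

Let $A$ and $B$ be the $n\times n$ payoff matrices of the row and column player. All $2n^2$ entries are independent with law $\nu$. Running time counts arithmetic operations and comparisons on real numbers.

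### Previous results

Finding a Nash equilibrium of a bimatrix game is PPAD-complete in the worst case [5], and hardness persists under random perturbations of constant size [4]. The best results I know for random games are the following.

- **Bárány, Vempala and Vetta [2].** For Gaussian or uniform $\nu$, an equilibrium with supports of size two exists with probability $1-O(1/\log n)$. Their algorithm therefore takes time $O(n^3\log\log n)$ with high probability. They asked for expected polynomial time, through either a new algorithm or a better analysis.
- **Collevecchio, Lugosi, Vetta and Zhang [6].** Writing in 2025, they report that this question had been unsolved for twenty years. They obtain expected polynomial time for win-lose games with Bernoulli$(p)$ entries, for nearly all $p=p(n)$. Their method uses the directed graph of a 0/1 game and does not cover Gaussian or uniform payoffs.

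The obstacle is that the known general algorithms take exponential time. A search for small supports must therefore fail with probability at most $e^{-Cn}$, for a sufficiently large constant $C$.

### New results

For $x\sim\nu$ put
$$\Lambda(t)=\log \mathbb E e^{tx},\qquad r(t)=t\Lambda'(t)-\Lambda(t),\qquad \tau(t)=t\sqrt{\Lambda''(t)}.$$
Call $\nu$ **regular with exponent $\beta\in[0,1]$** if it has a log-concave density, $\Lambda$ is finite on $\mathbb R$, and there are constants $c,C>0$ with
$$c\,r(t)^\beta\le\tau(t)^2\le C\,r(t)^\beta\qquad(t\ge1).$$
The standard Gaussian is regular with $\beta=1$, since $\tau^2=2r=t^2$. The uniform law on $[-1,1]$ is regular with $\beta=0$, since $\tau^2=1-t^2/\sinh^2t$.

*Support enumeration* tests all pairs of equal-size supports, in increasing order of size, until it finds an equilibrium.

**Theorem 1.** Let $\nu$ be regular.

1. The running time $T$ of support enumeration satisfies $\mathbb E T^j=O(n^{7j})$ for every fixed $j\ge1$.
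2. If $\nu$ is Gaussian, or if $\beta<1$ (in particular if $\nu$ is uniform), a deterministic algorithm finds an exact Nash equilibrium in expected time $n^2(\log n)^{O(1)}$.

Part 2 is nearly linear in the input size, so it also improves the high-probability time bound of [2].

Let $F_d(n)$ be the probability that no equilibrium has both supports of size exactly $d$.

**Theorem 2.** Let $\nu$ be regular. The following hold for all sufficiently large $n$.

**(a)** For each fixed $d\ge2$ there is $c_d>0$ such that $F_d(n)\le\exp\big(-c_d(\log n)^{(d-1)(2-\beta)}\big)$.

**(b)** There are $c,\lambda_0>0$, depending only on $\nu$, such that for each fixed $\lambda\ge\lambda_0$ and $d=\lfloor(\log n)/\lambda\rfloor$,
$$F_d(n)\le e^{-c\lambda n}.$$

**(c)** For Gaussian payoffs, $F_2(n)\le n^{-\pi/2+o(1)}$.

### Method and credit

The starting point is the game modification method of Wu, McMahan, Chen, Chen, Zhu and Xie [13]. To install a prescribed equilibrium in a zero-sum game, they impose linear indifference equations on its support and keep unused actions worse by a margin. They then use randomness to make a bordered payoff matrix invertible, while the margin absorbs the perturbation.

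We use this scheme as a proof device for general-sum games. We install about $n^{1.04}$ candidate equilibria by overwriting small blocks with random solutions of the indifference equations. The bordered determinant appears as a Jacobian, and it controls how detectable an installed block is. A margin protects each candidate from the other modifications. Finally, we show that all the modifications together cost only a factor $e^{o(n)}$ in probability.

Several other ideas are borrowed. Exponential tilting is Cramér's. Jacobian computations of this kind appear in [10, 11]. Comparison with a planted model follows [1]. Passing to a largest disjoint family to obtain concentration is due to Bollobás [3], and disjoint families are also used in [6].

## 2. Preliminaries

Shifting payoffs changes neither the equilibria nor $r$ and $\tau$. We therefore assume that $\nu$ has mean zero, so $\Lambda\ge0$. The constants $c,C$ depend only on $\nu$ and may change from line to line.

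Since $r'(t)=\tau(t)^2/t$, the function $r$ increases to infinity on $(0,\infty)$. For $t\ge1$, regularity also gives $tr'(t)\le Cr(t)$. Together with the convexity of $\Lambda$, this yields a constant $K\ge1$ such that
$$0\le\Lambda(2t)-2\Lambda(t)\le r(2t)\le Kr(t)\qquad(t\ge1).\tag{1}$$

A **site** of size $d$ is a pair $e=(I,J)$ of $d$ rows and $d$ columns. Its **cells** are the elements of $I\times J$. To test a site, solve
$$\begin{pmatrix}A_{IJ}&-\mathbf 1\\ \mathbf 1^{\top}&0\end{pmatrix}\binom qv=\binom{0}{1}$$
and the analogous system for $p$ with $B_{IJ}^\top$. Then check that $p,q>0$ and that no unused action is better. This costs $O(d^3+nd)$. Almost surely all these matrices are invertible and the game is nondegenerate, so every equilibrium arises in this way [12].

We use three published tools.

**Log-concavity** [8, §5]. Linear images of log-concave random vectors are log-concave. A log-concave variable $z$ with mean 0 and variance 1 has density at most 1 everywhere and at least $1/8$ at 0. It satisfies $\mathbb P(|z|>t)\le e^{1-t}$. A log-concave density on $\mathbb R^2$ with mean zero and identity covariance is bounded by an absolute constant. We always use log-concave versions of densities.

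**Self-bounding functions** [9]. Let $Y\ge0$ be a function of independent variables. Suppose that for each variable $v$ there is a function $Y_v$ not depending on $v$, with $0\le Y-Y_v\le1$ and $\sum_v(Y-Y_v)\le aY$. Then
$$\mathbb P(Y\le\mathbb EY-t)\le\exp\Big(-\frac{t^2}{2(a\,\mathbb EY+t/3)}\Big).\tag{2}$$

**Suen's inequality** [7]. Let events $E_e$ be indexed by the vertices of a graph. Suppose that any two disjoint vertex sets with no edge between them index independent families. Then
$$\mathbb P(\text{no }E_e\text{ occurs})\le\exp\Big(-\sum_e\mathbb P(E_e)+\Delta e^{2\Delta'}\Big),\tag{3}$$
where $\Delta=\sum_{e\sim e'}\mathbb P(E_e\cap E_{e'})$ and $\Delta'=\max_e\sum_{e'\sim e}\mathbb P(E_{e'})$.

## 3. A random block that makes a player indifferent

Sections 3–6 treat two regimes.

- In the **fixed regime**, $d\ge2$ is a constant.
- In the **logarithmic regime**, $d=\lfloor(\log n)/\lambda\rfloor$ for a constant $\lambda\ge\lambda_0$.

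Here $\lambda_0$ is sufficiently large in terms of $\nu$, and $n$ is sufficiently large in terms of $\nu$ and the constant $d$ or $\lambda$. The constants $c,C$ do not depend on $d$ or $\lambda$. Put
$$\delta=\frac1{100},\qquad \ell=\frac{\log n}{d}\ge\lambda_0,\qquad \tau_0=\ell^{\beta/2},\qquad u=\log\frac{n}{\tau_0d^{5/4}}.$$
Thus $u=\log n-O(\log\log n)$.

For $\theta\in(0,\infty)^d$ write
$$m_j=\Lambda'(\theta_j),\quad \sigma_j=\sqrt{\Lambda''(\theta_j)},\quad r_j=r(\theta_j),\quad \tau_j=\theta_j\sigma_j,\quad R=\sum_jr_j.$$
From now on $\tau$ denotes the vector $(\tau_j)$, and $|\cdot|$ is the Euclidean norm. Define
$$\Theta=\{\theta:\ |r_j-\ell|\le\delta\ell\text{ for all }j,\ \ u\le R\le u+1\}.$$
On $\Theta$ we have $\theta_j\ge1$ and $c\tau_0\le\tau_j\le C\tau_0$. The opponent's mixed strategy will be proportional to $\theta$.

For $x\in\mathbb R^d$ and $T\subseteq[d]$, put $z_j=(x_j-m_j)/\sigma_j$ and
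$$S_T(x)=\sum_{j\in T}\big(\theta_jx_j-\Lambda(\theta_j)\big)=\sum_{j\in T}(r_j+\tau_jz_j),\qquad S=S_{[d]}.$$
So $S(x)$ is an increasing affine function of the payoff of a row $x$ against that strategy.

Let $P_\theta$ be the law with density $e^{S}$ relative to $\nu^d$. Under $P_\theta$ the $z_j$ are independent and log-concave, with mean 0 and variance 1. Hence $S_T$ has density at most $1/|\tau_T|$ under $P_\theta$. For $|T|\ge d-1$ and any $a$, it follows that
$$\nu^d(S_T\ge u-a)=\mathbb E_\theta\big[e^{-S_T};\,S_T\ge u-a\big]\le\frac{e^{a-u}}{|\tau_T|}\le\frac{Ce^ad^{3/4}}{n}.\tag{4}$$

In the logarithmic regime, define $\theta_*>0$ by $r(\theta_*)=2\lambda$. It does not depend on $n$, and $\theta_j\le\theta_*$ on $\Theta$. Put
$$U=\frac{\log d}{20\,\theta_*}.$$

**Proposition 3.** There is a law $Q$ on $d\times d$ matrices, with density $\rho$ relative to $\nu^{d\times d}$, and a map $X\mapsto\theta(X)\in\Theta$ on $\{\rho>0\}$, with the following properties.

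**(Q1)** If $\rho(X)>0$, then every row satisfies $S(X_i)=R$ for $\theta=\theta(X)$. In the logarithmic regime, all entries of $X$ are also at most $U$. The coordinates of $\theta(X)$ are exchangeable under $Q$.

**(Q2)** $\rho\le\binom nd/M$, where $M=(c\,d^{1/4})^d\,\ell^{(d-1)(1-\beta/2)}$.

**(Q3)** If $a\ge1$ and $b\le2d/3$, the marginal of $Q$ on any $a\times b$ submatrix has density at most $n^{ab/d+3\delta a}$ relative to $\nu^{a\times b}$.

**(Q4)** There is a function $h$ with $\int e^h\,d\nu=1$ and the following property. If $\rho(X)>0$ and $W$ is a union of $s\le1.8d$ distinct lines (rows or columns), then
$$\sum_{(i,j)\in W}h(X_{ij})\ge0.53\,s\log n.$$

**Proof.**

*Step 1: construction.* Let $V=\int_\Theta\prod_j\sigma_j\,d\theta$. We claim that
$$V\ge(\delta\ell/2)^{d-1}(C\tau_0)^{-d}.\tag{5}$$
Note that $\sigma_j\,d\theta_j=dr_j/\tau_j$, and write $r_j=u/d+y_j$. Require the first $d-1$ partial sums of the $y_j$ to lie in $[-\delta\ell/4,\delta\ell/4]$, and the total sum to lie in $[0,1]$. This region has volume $(\delta\ell/2)^{d-1}$. On it $|y_j|\le\delta\ell/2$, and also $|u/d-\ell|\le\delta\ell/2$. So it corresponds to a subset of $\Theta$, which proves (5).

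Sample $\theta\in\Theta$ with density $V^{-1}\prod_j\sigma_j$. Given $\theta$, sample the rows of $X$ independently from $P_\theta$ conditioned on the hyperplane $S=R$, that is, on $\tau\cdot z=0$. Let $Z_{ij}=(X_{ij}-m_j)/\sigma_j$.

Let $g$ be the density of $\tau\cdot z$ at 0 under $P_\theta$. Then $g\ge1/(8|\tau|)$. We record the following fact.

**(M)** Given $\theta$, if $|T|\le2d/3$, then the coordinates in $T$ of a row of $X$ have density at most $C$ relative to their law under $P_\theta$.

Indeed, this density is a value of the density of $\sum_{j\notin T}\tau_jz_j$, divided by $g$. It is therefore at most $8|\tau|/|\tau_{T^c}|\le C$.

*Step 2: a good event.* Let $\mathcal G$ be the event that

- (G1) $\sum\tau_j|Z_{ij}|\le\delta\log n$ along every row and every column;
- (G2) $|\det(Z-\mathbf 1\tau^\top)|\ge c_1^d\sqrt{d!}\,|\tau|$, for a small constant $c_1>0$;
- (G3) in the logarithmic regime, all $X_{ij}\le U$.

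We show that, given $\theta$, each condition fails with probability at most $1/6$.

For (G1), split each row into two nearly equal parts, each of size at most $2d/3$. If $W$ is one of these parts or a column, then (M) and the log-concave tail bound give $\mathbb E\exp(\frac12\sum_W|Z_{ij}|)\le C^d$. Apply Markov's inequality to these $3d$ sets. With probability at least $5/6$, every line has $\sum|Z_{ij}|\le C'd$. Since $\tau_j\le C\sqrt\ell$ and $\log n=\ell d$, this implies (G1) when $\lambda_0$ is large.

For (G2), the rows $Z_i$ lie in $\tau^\perp$. Using an orthonormal basis that contains $\tau/|\tau|$, we get
$$|\det(Z-\mathbf 1\tau^\top)|=\left|\det\begin{pmatrix}Z&-\mathbf 1\\ \tau^\top&0\end{pmatrix}\right|=|\tau|\prod_{i=2}^dD_i,$$
where $D_i$ is the distance from $Z_i$ to the affine hull of $Z_1,\dots,Z_{i-1}$. Almost surely this hull has codimension $k_i=d-i+1$ in $\tau^\perp$.

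For a unit vector $w\in\tau^\perp$, the pair $(w\cdot z,\ \tau\cdot z/|\tau|)$ is log-concave under $P_\theta$, with mean zero and identity covariance. Conditioning on the second coordinate being 0 shows that $w\cdot Z_i$ has density at most $C$. Hence
$$\mathbb E|w\cdot Z_i-a|^{-1/2}\le C\quad\text{for all }a\in\mathbb R.$$

Condition on the earlier rows, and choose $w$ uniformly among the unit normals to their hull within $\tau^\perp$. The mean square of $w\cdot(Z_i-Z_1)$ over $w$ is $D_i^2/k_i$. Jensen's inequality therefore gives
$$\mathbb E\big[(D_i/\sqrt{k_i})^{-1/2}\,\big|\,Z_1,\dots,Z_{i-1}\big]\le C.$$
Multiplying these bounds, $\mathbb E\big(\prod_iD_i/\sqrt{(d-1)!}\big)^{-1/2}\le C^d$. Markov's inequality gives (G2) with probability at least $5/6$ when $c_1$ is small.

For (G3), fact (M) and Markov's inequality give
$$\mathbb P(X_{ij}>U)\le Ce^{\Lambda(61\theta_*)-60\theta_*U}=O_\lambda(d^{-3}).$$
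A union bound over the $d^2$ entries suffices.

Thus $\mathbb P(\mathcal G)\ge1/2$. Let $Q$ be the law of $X$ conditioned on $\mathcal G$.

*Step 3: the density.* On $\mathcal G$ the rows of $X$ are affinely independent. They therefore determine the hyperplane $\{x:\theta\cdot(x-m(\theta))=0\}$. This hyperplane determines $\theta$: its normal gives the direction of $\theta$, and $t\mapsto\theta\cdot m(t\theta)$ is strictly increasing. So $\theta$ is a function of $X$ on $\mathcal G$.

Write $X=(X',y)$, where $y$ is the last column. The equations
$$\Psi_i:=\theta\cdot(X_i-m(\theta))=0\qquad(1\le i\le d)$$
express $y$ as a smooth function of $(\theta,X')$. If $f$ is the Lebesgue density of $\nu^{d\times d}$, then $(\theta,X')$ has Lebesgue density
$$\frac{\prod_j\sigma_j}{V}\Big(\frac{e^R}{g\,\theta_d}\Big)^df(X',y).$$
Moreover,
$$\frac{\partial\Psi_i}{\partial\theta_j}=\sigma_j(Z_{ij}-\tau_j),\qquad \frac{\partial y}{\partial\theta}=-\frac1{\theta_d}\frac{\partial\Psi}{\partial\theta}.$$
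The map $(\theta,X')\mapsto X$ is injective on $\mathcal G$. Changing variables gives
$$\rho(X)=\frac{(e^R/g)^d}{\mathbb P(\mathcal G)\,V\,|\det(Z-\mathbf 1\tau^\top)|}$$
on the image of $\mathcal G$, and $\rho=0$ elsewhere. This proves (Q1), since the construction is invariant under column permutations.

We have $e^R/g\le Ce^u\tau_0\sqrt d=Cn\,d^{-3/4}$. With (5) and (G2), this yields
$$\rho\le C^dn^dd^{-5d/4}(\tau_0/\ell)^{d-1}.$$
Since $\binom nd\ge(n/d)^d$, (Q2) follows.

*Step 4: (Q3) and (Q4).* Consider $a$ rows and a set $T$ of $b\le2d/3$ columns. Given $\theta$, fact (M) bounds the density of this submatrix relative to $\nu^{a\times b}$ by $\prod_i\big(Ce^{S_T(X_i)}\big)$. On $\mathcal G$,
$$S_T(X_i)\le(1+\delta)\ell b+\delta\log n\le(b/d+2\delta)\log n.$$
Restrict to $\mathcal G$, average over $\theta$, and normalize. The resulting density is at most $2C^an^{ab/d+2\delta a}$, which proves (Q3).

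Finally, choose $t>0$ with $r(t)=(1-\delta)\ell$, and put $h(x)=tx-\Lambda(t)$. Since $t\le\theta_j$,
$$h(X_{ij})=tm_j-\Lambda(t)+t\sigma_jZ_{ij}\ge(1-\delta)\ell-\tau_j|Z_{ij}|.$$
A union of $s\le1.8d$ lines has at least $ds-s^2/4\ge0.55\,ds$ cells. By (G1), the sum of $h$ over this union is at least $(0.99\cdot0.55-0.01)\,s\log n\ge0.53\,s\log n$. ∎

## 4. Installing many blocks at small cost

Set $\mu=M^2$ in the fixed regime and $\mu=n^{1.2}$ in the logarithmic regime. In the first case $M$ is polylogarithmic in $n$, and in the second it is superpolynomial. So in both cases $\mu\le\min(M^2,n^{1.2})$.

Give each site $e=(I,J)$ of size $d$ an independent uniform variable $\xi_e\in[0,1]$. Call $e$ **marked** if
$$\xi_e<\mu\binom nd^{-2}\rho(A_{IJ})\,\rho(B_{IJ}^\top).$$
The right side is at most 1 by (Q2). So each site is marked with probability $\mu\binom nd^{-2}$, and the expected number of marked sites is $\mu$.

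Sites with disjoint cells are marked independently. Conditioned on a given family of such sites being marked, their blocks $A_{IJ}$ and $B_{IJ}^\top$ are independent with law $Q$. All other entries remain independent with law $\nu$.

We will use the following elementary bound. A uniformly random $d$-subset of $[n]$ meets a given $d$-subset in at least $a$ points with probability at most $(d^2/n)^a$.

**Lemma 4.** Given that $e$ is marked, the expected number of other marked sites sharing a cell with $e$ is at most $n^{-0.05}+\mu n^{-1.7}$.

**Proof.** Let $e'\ne e$ share $a\ge1$ rows and $b\ge1$ columns with $e$. Condition on $\xi_e$ and on the payoffs in the cells of $e$.

*Small overlaps: $a+b\le d/5$.* Integrate over the other cells of $e'$ and apply (Q3) to both players. Since $2ab/d\le(a+b)/10$, the site $e'$ is marked with probability at most
$$\mu\binom nd^{-2}n^{2ab/d+3\delta(a+b)}\le\mu\binom nd^{-2}n^{0.13(a+b)}.$$
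These sites contribute at most
$$\mu\sum_{a,b\ge1}(d^2n^{-0.87})^{a+b}\le\mu n^{-1.7}.$$

*Large overlaps: $a+b>d/5$.* The cells of $e'$ outside $e$ form a union of $s=2d-a-b$ lines of $e'$, where $1\le s\le1.8d$. Their payoffs are still independent with law $\nu$. If $e'$ is marked, both players' payoffs there satisfy the inequality in (Q4). Since $\int e^h\,d\nu=1$, Markov's inequality bounds the probability of this by $n^{-1.06s}$.

At most $(s+1)(dn)^s\le(2dn)^s$ sites have a given value of $s$. They contribute at most
$$\sum_{s\ge1}(2dn^{-0.06})^s\le n^{-0.05}.\qquad∎$$

Call a family of sites **admissible** if it satisfies the following condition.

- In the fixed regime, no two members share a row or a column.
- In the logarithmic regime, no two members share a cell. In addition, for each member $(I,J)$, the family covers at most one cell of $\{i\}\times J$ for each $i\notin I$, and at most one cell of $I\times\{j\}$ for each $j\notin J$.

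Subfamilies of admissible families are admissible. Let $Y$ be the largest size of an admissible family of marked sites.

**Lemma 5.** If $2n^{-0.05}\le\varepsilon\le1/6$, then
$$\mathbb P\big(Y<(1-2\varepsilon)\mu\big)\le\exp\big(-\varepsilon^2\mu/(3d^2)\big).$$

**Proof.** First delete every marked site that shares a cell with another marked site. By Lemma 4, the expected number deleted is at most $\mu(n^{-0.05}+n^{-0.5})$.

Next delete every remaining site at which admissibility fails. The sites witnessing such a failure have disjoint cells, so their marks are independent. In the fixed regime, the expected number deleted is therefore at most $2\mu^2d^2/n$.

In the logarithmic regime, suppose two cells of $\{i\}\times J$ are covered. Then either one other site has two columns in $J$, or two other sites share a row and each has a column in $J$. The condition on $I\times\{j\}$ is symmetric. So the expected number deleted is at most
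$$2\mu^2(d^2/n)^2+2\mu^3(d^2/n)^3\le\mu n^{-0.5}.$$
In both regimes we obtain $(1-\varepsilon)\mu\le\mathbb EY\le\mu$.

Now view $Y$ as a function of the independent variables $(A_{ij},B_{ij})$ and $\xi_e$. The mark of a site uses $d^2+1$ of them. Let $Y_v$ be the largest size of an admissible family of marked sites none of which uses $v$.

Each variable is used by at most one member of an admissible family, so $0\le Y-Y_v\le1$. Also $Y_v=Y$ unless $v$ is used by a fixed optimal family. Hence $\sum_v(Y-Y_v)\le(d^2+1)Y$. Apply (2) with $t=\varepsilon\mu$. ∎

**The modification experiment.** Sample a random game. Independently choose $k$ uniformly random sites and, for each site, two independent blocks with law $Q$. If the sites are distinct and form an admissible family, overwrite $A_{IJ}$ and $B_{IJ}^\top$ at each site with its blocks.

Let $\theta,\theta'$ be the vectors associated with the two blocks at $(I,J)$. They define a **candidate**: the column strategy $q\propto\theta$ on $J$, and the row strategy $p\propto\theta'$ on $I$. By (Q1), each player is indifferent among the actions in their own support. So the candidate is an equilibrium if
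$$S(A_{iJ})\le R\quad\text{for all }i\notin I,\tag{6}$$
and the corresponding condition holds for $B^\top$ and $\theta'$.

Let $\zeta_k$ be the probability that the sites are distinct and admissible, but no candidate is an equilibrium of the modified game.

**Proposition 6.** If $2n^{-0.05}\le\varepsilon\le1/6$ and $1\le k\le\varepsilon\mu$, then
$$F_d(n)\le\exp\big(-\varepsilon^2\mu/(3d^2)\big)+e^{6\varepsilon k}\zeta_k.$$

**Proof.** Let $\mathcal B$ be the event that the unmodified game has no equilibrium with supports of size $d$. Let $W_k$ count the ordered $k$-tuples of distinct marked sites that form an admissible family.

A fixed admissible tuple is marked with probability $\mu^k\binom nd^{-2k}$. Given this, the game has exactly the law of the game modified at those sites. Summing over tuples,
$$\mathbb E[W_k\mathbf 1_{\mathcal B}]\le\mu^k\zeta_k.$$
On the other hand, if $Y\ge(1-2\varepsilon)\mu$, then
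$$W_k\ge(Y-k)^k\ge(1-3\varepsilon)^k\mu^k\ge e^{-6\varepsilon k}\mu^k.$$
Hence $\mathbb P(\mathcal B,\ Y\ge(1-2\varepsilon)\mu)\le e^{6\varepsilon k}\zeta_k$. Add the bound of Lemma 5. ∎

## 5. Fixed supports: proof of Theorem 2(a)

Condition on admissible sites and on their blocks. Whether the candidate at $(I,J)$ is an equilibrium depends only on $A_{I^cJ}$ and $B_{IJ^c}$. These entries have not been overwritten, and different candidates use disjoint sets of them.

By (4) and (6), the candidates are therefore equilibria independently, each with probability at least
$$(1-Cd^{3/4}/n)^{2n}\ge\gamma,$$
where $\gamma\in(0,1)$ depends only on $d$ and $\nu$. Thus $\zeta_k\le e^{-\gamma k}$.

Apply Proposition 6 with $\varepsilon=\gamma/12$ and $k=\lfloor\varepsilon\mu\rfloor$. It gives
$$F_d(n)\le e^{-\varepsilon^2\mu/(3d^2)}+e^{-\gamma k/2}.$$
Since $\mu=M^2$ is a constant multiple of $(\log n)^{(d-1)(2-\beta)}$, this proves (a). ∎

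## 6. Logarithmic supports: proof of Theorem 2(b)

We now install more than $n$ candidates, so they share rows and columns. Admissibility ensures that each unused action has at most one overwritten payoff against a given candidate. We give the candidates enough margin to absorb that change.

Fix $\theta\in\Theta$. Call $x\in\mathbb R^d$ a **threat** if $S(x)\ge R$, or if this inequality holds after some single coordinate of $x$ is replaced by $U$. Put $L=\lceil8K\rceil$, with $K$ from (1).

**Lemma 7.** Let $x\sim\nu^d$.

1. $\mathbb P(x\text{ is a threat})\le d^{0.9}/n$.
2. Let $x'$ be obtained from $x$ by keeping a fixed set of at most $2d/L$ coordinates and resampling the rest independently. Then $\mathbb P(x\text{ and }x'\text{ are threats})\le n^{-1.6}$.

**Proof.** Suppose $x$ is a threat. Either $S(x)\ge u-2\theta_*U$, or there is a coordinate $j$ with
$$x_j<-U\quad\text{and}\quad S_{[d]\setminus\{j\}}(x)\ge u-\theta_*U.$$
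By (4), the first case has probability at most $Cd^{0.85}/n$.

For each $j$, the two conditions of the second case are independent. Since $\Lambda(-60\theta_*)<\infty$, we have $\mathbb P(x_j<-U)=O_\lambda(d^{-3})$. By (4) and a union bound, the second case has probability $O_\lambda(d^{-2})\,d^{0.8}/n$. This proves part 1.

Every threat satisfies $S_T\ge u-\log d$ for one of the $d+1$ sets $T$ with $|T|\ge d-1$. In the expectation $\mathbb Ee^{S_T(x)+S_{T'}(x')}$, a variable that appears once contributes a factor 1. By (1), a variable that appears twice contributes at most $e^{(1+\delta)K\ell}$. At most $d/(4K)$ variables appear twice, so the expectation is at most $n^{0.3}$.

Markov's inequality now bounds the probability in part 2 by
$$(d+1)^2d^2e^{-2u}n^{0.3}=n^{-1.7+o(1)}.\qquad∎$$

Let $J$ be an ordered $d$-tuple of distinct columns. Call $(J,\theta)$ **safe for $A$** if none of the $n$ vectors $A_{iJ}$ is a threat. Let $\psi(A)$ be the probability of this when $J$ is uniform and $\theta$ is independently distributed as $\theta(X)$, $X\sim Q$. By exchangeability, $\psi(A)$ is unchanged if $J$ is instead a uniform $d$-set listed in increasing order. Put
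$$N=\lceil\exp(d^{0.95})\rceil=n^{o(1)}.$$

**Lemma 8.** $\mathbb P\big(\psi(A)\le1/(4N)\big)\le\exp\big(-\lambda n/(5L)\big)$.

**Proof.** Fix $N$ words in $[L]^d$, any two of which agree in at most $2d/L$ positions. Such words exist: by Hoeffding's inequality, $N$ random words fail this requirement with probability at most $N^2e^{-2d/L^2}<1$.

A *panel* is a $d\times L$ array of distinct column indices, together with a vector $\theta\in\Theta$. Each word selects one index from each row of the array, and so defines a $d$-tuple $J$. The panel *fails* if none of its $N$ pairs $(J,\theta)$ is safe.

We first show that a fixed panel fails with probability at most $n^{-1/2}$. By Lemma 7(2), the probability that some row of $A$ threatens two of its tuples is at most $nN^2n^{-1.6}=n^{-0.6+o(1)}$.

If this does not happen and the panel fails, then each tuple is threatened by a row that threatens no other tuple. This last event is preserved when rows are added. Its probability is therefore at most twice its probability with a Poisson$(2n)$ number of independent rows.

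In the Poisson model, the numbers of such rows for the different tuples are independent Poisson variables. By Lemma 7(1), their means are at most $2d^{0.9}$. The event thus has probability at most
$$2\big(1-e^{-2d^{0.9}}\big)^N\le2\exp\big(-e^{d^{0.95}-2d^{0.9}}\big)\le1/n.$$
This proves the bound for one panel.

Now use a uniformly random permutation of the columns to form $w=\lfloor n/(Ld)\rfloor$ disjoint panels. Give each panel an independent $\theta$ with the law above. Given these choices, the panels fail independently. Hence
$$\mathbb P(\text{at least }w/2\text{ panels fail})\le2^wn^{-w/4}.$$

Condition instead on $A$. Each of the $wN$ pairs is safe with probability $\psi(A)$. If $\psi(A)\le1/(4N)$, the expected number of panels that do not fail is at most $w/4$. Then at least $w/2$ panels fail with conditional probability at least $1/2$. Therefore
$$\mathbb P\big(\psi(A)\le1/(4N)\big)\le2^{w+1}n^{-w/4}.$$
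The lemma follows because $w=o(n)$ and $w\log n=(1+o(1))\lambda n/L$. ∎

**Proof of Theorem 2(b).** In the modification experiment, let $(A,B)$ be the game before overwriting. Call a candidate safe if $(J,\theta)$ is safe for $A$ and $(I,\theta')$ is safe for $B^\top$. Given $(A,B)$, and without conditioning on admissibility, the $k$ candidates are safe independently, each with probability $\psi(A)\psi(B^\top)$.

If the sites are distinct and admissible, every safe candidate is an equilibrium of the modified game. Indeed, for $i\notin I$, at most one coordinate of $A_{iJ}$ is overwritten, and by (Q1) its new value is at most $U$. Since $S$ is increasing in each coordinate and $A_{iJ}$ was not a threat, (6) holds. The same argument applies to the column player.

By Lemma 8,
$$\zeta_k\le2e^{-\lambda n/(5L)}+e^{-k/(16N^2)}.$$
Apply Proposition 6 with $\mu=n^{1.2}$, $\varepsilon=2n^{-0.05}$ and $k=\lfloor n^{1.04}\rfloor$. For large $n$ we obtain
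$$F_d(n)\le e^{-n^{1.1}/d^2}+e^{12n^{0.99}}\Big(2e^{-\lambda n/(5L)}+e^{-n^{1.04-o(1)}}\Big)\le e^{-\lambda n/(6L)}.$$
The constant $L$ depends only on $\nu$. ∎

## 7. Gaussian supports of size two: proof of Theorem 2(c)

For Gaussian payoffs, part (a) gives only $F_2(n)\le n^{-c}$. The near-linear algorithm needs an exponent of at least 1, so we compute the constant. The first-moment calculation follows Rényi and Sulanke [11].

Let $t=\sqrt{2\log n}$, and fix a small $\kappa>0$. Write $\varphi$ and $\Phi$ for the standard normal density and distribution function.

For a site $(I,J)$ of size two, let $X_1,X_2$ be the rows of $A_{IJ}$. Let $w=(\cos\alpha,\sin\alpha)$ be the unit normal to $X_1-X_2$ with $|\alpha|<\pi/2$. Write $X_i=vw+y_iw^\perp$.

The sum and difference of $X_1,X_2$ are independent and rotation invariant. So $\alpha$ is uniform, and $v\sim N(0,1/2)$ is independent of $(\alpha,y_1,y_2)$. The density of $v$ is $2\sqrt\pi\,\varphi(v)^2$.

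Let $E_A$ be the event that
$$\alpha\in[\kappa,\tfrac\pi2-\kappa],\qquad |y_1|,|y_2|\le\sqrt t,\qquad v\ge t-1,\qquad w\cdot A_{iJ}\le v\ \text{ for all }i\notin I.$$
Define $E_B$ in the same way from $B^\top$, and put $E_{(I,J)}=E_A\cap E_B$. On this event, $(I,J)$ supports an equilibrium.

With $\eta=\frac12-\frac{2\kappa}\pi$, we have
$$\mathbb P(E_A)=(\eta-o(1))\int_{t-1}^\infty2\sqrt\pi\,\varphi(v)^2\Phi(v)^{n-2}\,dv.$$
Substitute $x=1-\Phi(v)$ and use $\varphi(v)\ge vx\ge(t-1)x$. Since $n(1-\Phi(t-1))\to\infty$, this gives
$$\mathbb P(E_A)\ge(\eta-o(1))\,\frac{2\sqrt\pi\,t}{n^2}.$$
As $A$ and $B$ are independent,
$$\sum_e\mathbb P(E_e)=\binom n2^2\mathbb P(E_A)^2\ge(2\pi\eta^2-o(1))\log n.$$

The event $E_{(I,J)}$ depends only on columns $J$ of $A$ and rows $I$ of $B$. So (3) applies to the graph that joins distinct sites sharing a row or a column.

On $E_A$, both rows of $A_{IJ}$ have norm at least $t-1$, and all four entries are at least $(t\sin\kappa)/2$. A standard Gaussian pair has norm at least $t-1$ with probability $n^{-1+o(1)}$. A single entry is at least $(t\sin\kappa)/2$ with probability at most $n^{-\kappa'}$, where $\kappa'=(\sin\kappa)^2/4$. In particular $\mathbb P(E_e)\le n^{-4+o(1)}$. Each site has $O(n^3)$ neighbours, so $\Delta'=o(1)$.

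Consider two adjacent sites sharing $a$ rows and $b$ columns. There are $O(n^{8-a-b})$ such pairs. If both events occur, each of the $4-a$ rows involved contains a specified pair of entries of $A$ with norm at least $t-1$. The same holds for each of the $4-b$ columns in $B$.

Since $(a,b)\ne(0,0),(2,2)$, at least one of the following also holds.

- We have $a\ge1$ and $b\le1$. Then a shared row of $A$ contains a third specified entry that is at least $(t\sin\kappa)/2$.
- We have $b\ge1$ and $a\le1$. Then a shared column of $B$ contains such an entry.

All these conditions concern disjoint entries. So both events occur with probability at most $n^{-(8-a-b)-\kappa'+o(1)}$, and $\Delta=o(1)$.

By (3), $F_2(n)\le n^{-2\pi\eta^2+o(1)}$. Letting $\kappa\to0$ proves (c). ∎

## 8. The algorithms: proof of Theorem 1

### Support enumeration

Fix $j\ge1$, and let $d=\lfloor(\log n)/\lambda\rfloor$.

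- If there is an equilibrium with supports of size 3, then $T=O(n^7)$.
- If there is one with supports of size $d$, then $T=O(n^{2d+3})\le\exp(3(\log n)^2/\lambda)$.
- Almost surely $T=O(4^nn^3)\le5^n$.

By Theorem 2(a) and (b),
$$\mathbb ET^j\le O(n^{7j})+\exp\Big(\big(\tfrac{3j}\lambda-c_3\big)(\log n)^2\Big)+5^{jn}e^{-c\lambda n}.$$
For $\lambda$ large in terms of $j$ and $\nu$, the last two terms tend to zero. This proves part 1. The parameter $\lambda$ appears only in the analysis.

### A faster search for small supports

**Lemma 9.** For $d\in\{2,3\}$ there is a deterministic procedure Search$(d)$ with worst-case time $n^d(\log n)^{O(1)}$. It either returns a Nash equilibrium or reports failure. For large $n$ it fails with probability at most $F_d(n)+e^{-(\log n)^3}$.

**Proof.** Let $H=(\log n)^4$. Let $k_{ij}$ be the rank of $A_{ij}$ within column $j$, with rank 1 for the largest entry. For each $d$-set $J$ define the list
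$$\mathcal L_A(J)=\Big\{i:\ \prod_{j\in J}k_{ij}\le3^dHn^{d-1}\Big\}.$$
Define $\mathcal L_B(I)$ from $B^\top$ in the same way.

For the analysis, put $\omega_{ij}=\nu((A_{ij},\infty))$. These variables are independent and uniform on $[0,1]$. The following statements hold for all $i,j,J$, except with probability $n^{O(1)}e^{-cH}$.

1. We have $k_{ij}\le3\max(n\omega_{ij},H)$ and $n\omega_{ij}\le3\max(k_{ij},H)$. This is Chernoff's bound, since $k_{ij}-1$ is Binomial$(n-1,\omega_{ij})$ given $\omega_{ij}$.
2. If $\prod_{j\in J}\omega_{ij}>H/n$, then another row strictly dominates row $i$ on $J$. Given row $i$, this fails with probability at most $(1-H/n)^{n-1}$.
3. At most $(\log n)^{O(1)}$ rows $i$ satisfy $\prod_{j\in J}\omega_{ij}\le(9H)^dH/n$. This is again Chernoff's bound, since a product of $d$ independent uniforms is at most $x\le1$ with probability at most $x(1+\log(1/x))^{d-1}$.

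Let $\mathcal E$ be the event that these statements hold for both $A$ and $B^\top$. Then $\mathbb P(\mathcal E^c)\le e^{-(\log n)^3}$.

On $\mathcal E$, the list $\mathcal L_A(J)$ contains every best response to every strategy supported on $J$. Indeed, a best response $i$ is not strictly dominated on $J$, so $\prod_{j\in J}\omega_{ij}\le H/n$. Hence
$$\prod_{j\in J}k_{ij}\le(3n)^d\prod_{j\in J}\max(\omega_{ij},H/n)\le(3n)^dH/n.$$

Also on $\mathcal E$, every list has polylogarithmic length. This follows from statement 3, because statement 1 gives $\omega_{ij}\le3Hk_{ij}/n$.

To build the lists, compute the ranks and sort each row by rank, in time $O(n^2\log n)$. For each row and each choice of $d-1$ columns, scan the sorted row for a last column, stopping when the product exceeds the threshold. The scans cost $O(n^d)$ plus a constant times the total length of the lists.

For each $J$ and each $d$-subset $I\subseteq\mathcal L_A(J)$, test the site $(I,J)$, checking deviations only within $\mathcal L_A(J)$ and $\mathcal L_B(I)$. Verify the first site that passes against all actions, in time $O(n)$. Return its strategies if they form an equilibrium. In every other case, report failure.

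On $\mathcal E$, the restricted test is exact, every equilibrium with supports of size $d$ is among the listed sites, and the total time is $n^d(\log n)^{O(1)}$. Stop and report failure if this time bound is exceeded. ∎

### The near-linear algorithm

Run Search$(2)$. If it fails, run Search$(3)$. If that also fails, run support enumeration.

Search$(2)$ fails with probability $O(1/n)$. This follows from Theorem 2(c) for Gaussian payoffs, and from Theorem 2(a) when $\beta<1$. So the first two stages have expected cost $n^2(\log n)^{O(1)}$.

By Theorem 2(a), Search$(3)$ fails with probability at most $e^{-c(\log n)^2}$. By Cauchy–Schwarz and part 1 with $j=2$, the expected cost of the last stage is at most
$$(\mathbb ET^2)^{1/2}\,e^{-c(\log n)^2/2}=o(1).$$
This proves part 2. ∎

**Scope.** The results concern square games with independent payoffs, in the real-arithmetic model. The constants have not been optimized, and the threshold on $n$ given by the proof of Theorem 2(b) is very large.

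## References

1. D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
2. I. Bárány, S. Vempala and A. Vetta. Nash equilibria in random games. *Random Structures & Algorithms* 31 (2007). Preliminary version in FOCS 2005.
3. B. Bollobás. The chromatic number of random graphs. *Combinatorica* 8 (1988).
4. S. Boodaghians, J. Brakensiek, S. Hopkins and A. Rubinstein. Smoothed complexity of 2-player Nash equilibria. FOCS 2020. arXiv:2007.10857.
5. X. Chen, X. Deng and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *Journal of the ACM* 56 (2009).
6. A. Collevecchio, G. Lugosi, A. Vetta and R.-R. Zhang. Finding a Nash equilibrium of a random win-lose game in expected polynomial time. arXiv:2510.12846 (2025).
7. S. Janson. New versions of Suen's correlation inequality. *Random Structures & Algorithms* 13 (1998).
8. L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms* 30 (2007).
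9. C. McDiarmid and B. Reed. Concentration for self-bounding functions and an inequality of Talagrand. *Random Structures & Algorithms* 29 (2006).
10. A. McLennan and J. Berg. Asymptotic expected number of Nash equilibria of two-player normal form games. *Games and Economic Behavior* 51 (2005).
11. A. Rényi and R. Sulanke. Über die konvexe Hülle von $n$ zufällig gewählten Punkten. *Z. Wahrscheinlichkeitstheorie* 2 (1963).
12. B. von Stengel. Computing equilibria for two-person games. In *Handbook of Game Theory*, vol. 3 (2002).
13. Y. Wu, J. McMahan, Y. Chen, Y. Chen, X. Zhu and Q. Xie. Minimally modifying a Markov game to achieve any Nash equilibrium and value. ICML 2024. arXiv:2311.00582.
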